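\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\la}{\lambda}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\numberwithin{equation}{section}

\begin{document}
\title[Asymptotics of $(q,t)$-Green polynomials]{An asymptotic formula for $(q,t)$-Green polynomials and the Martin boundary of the Macdonald--Young graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotics of the normalized $(q,t)$-Green polynomials, uniformly over all partitions of $n$, for all real $q,t\in(-1,1)$. The proof takes the logarithm of a matrix of Pieri coefficients and deduces that the Murnaghan--Nakayama coefficients are exponentially small on scattered skew diagrams. We obtain the following results: (i) the Martin boundary of the Young graph with Macdonald multiplicities is the Thoma simplex, and a sequence of diagrams converges in it exactly when its row and column frequencies converge; (ii) the law of large numbers conjectured by Vershik and Kerov holds for every ergodic central measure; (iii) the central limit theorem conjectured by Bufetov and Petrov holds, for all $q,t$ and with a bounded error; (iv) the measures defined by the $(q,t)$-Kostka polynomials have explicit limiting frequencies. Matveev's theorem on Kerov's conjecture is not used, and follows from (i).
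\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The theorem of Vershik and Kerov \cite{VK} describes the irreducible characters of large symmetric groups. Along a growing sequence of Young diagrams, the normalized characters converge exactly when the lengths of the rows and columns, divided by the number of boxes, converge. These limiting ratios are called frequencies, and they are the parameters in Thoma's list \cite{Tho} of the extreme characters of the infinite symmetric group. In other words, the theorem identifies the Martin boundary of the Young graph. Kerov, Okounkov and Olshanski \cite{KOO} extended it to Jack functions by expressing the Martin kernel through shifted Jack polynomials.

Kerov \cite{Ker} weighted the edges of the Young graph by the Pieri coefficients of the Macdonald functions and conjectured a list of the extreme non-negative harmonic functions, that is, of the minimal boundary. When $q=0$ and $1/t$ is a prime power, these functions describe the ergodic central measures on infinite triangular matrices over a finite field. Vershik and Kerov conjectured that the Jordan blocks of such a matrix obey a law of large numbers (see \cite{GKV,BP}). For the uniform measure, this law and a central limit theorem are due to Borodin \cite{Bor}. Bufetov and Petrov \cite{BP} proved the law for $q=0$ when the frequencies add up to one. They also conjectured a central limit theorem for distinct frequencies, which is known for Schur functions \cite{FM,Buf,Mel}. Kerov's conjecture was proved by Matveev \cite{Mat} for all $q,t\in(-1,1)$. A counterpart for unitary groups is studied by Cuenca and Olshanski \cite{CO}.

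Matveev's theorem classifies the extreme limit objects, but does not say what happens along a given sequence of diagrams. The Martin boundary of a graph can be larger than its minimal boundary, and for general $q,t$ no formula like that of \cite{KOO} is available. Bufetov and Gorin \cite{BG} proposed an approach through a conjectural monotonicity property. To the best of our knowledge, the Martin boundary, the general law of large numbers and the central limit theorem have all remained open. The purpose of this paper is to settle these three problems for all $q,t\in(-1,1)$.

Our main result is an asymptotic formula for the $(q,t)$-Green polynomials. Let $\la\vdash n$ grow in any way such that $\la_i/n\to\alpha_i$ and $\la'_j/n\to\beta_j$ for all $i,j$. Then for every partition $\mu$ without parts equal to $1$,
\begin{equation}\label{e:main}
\frac{X^{\la}_{\mu\cup(1^{n-|\mu|})}(q,t)}{X^{\la}_{(1^n)}(q,t)}\longrightarrow
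\prod_{r\in\mu}\Big(\frac{(1-q)^r}{1-q^r}\sum_i\alpha_i^r+(-1)^{r-1}\frac{(1-t)^r}{1-t^r}\sum_j\beta_j^r\Big),
\end{equation}
where $r$ runs over the parts of $\mu$.

Jing and Liu \cite{JL} showed that the Murnaghan--Nakayama coefficients can be read off from skew Macdonald functions at a difference of alphabets. They use this to compute Green polynomials by recursion. We study the same coefficients through the logarithm of a Pieri matrix, which is a special case of the matrix in their rule, and show that they are nearly local. Since the power sums commute, the ratio in \eqref{e:main} is then an average of nearly local statistics along a random tableau of shape $\la$. To find such an average it suffices to know the weights of tableaux up to a factor $e^{o(n)}$, and this precision can be reached with the Pieri rule. The passage from superexponential estimates to local averages is borrowed from the theory of hydrodynamic limits \cite{KOV}. Removing rows one at a time is reminiscent of the pole removal in \cite{Tho,Mat}.

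The paper is arranged as follows. Section 2 fixes the notation. In Section 3 we prove the locality of the Murnaghan--Nakayama coefficients (Lemma \ref{t:local}) and treat diagrams with short rows and columns. Section 4 separates the long rows and columns from the rest of a diagram. Section 5 contains the asymptotic formula (Theorem \ref{t:main}), the Martin boundary (Theorem \ref{t:martin}) and the law of large numbers (Theorem \ref{t:lln}). The central limit theorem (Theorem \ref{t:clt}) is proved in Section 6. In Section 7 we specialize to triangular matrices and to the $(q,t)$-Kostka polynomials.

\section{Macdonald functions and the Young graph}
We follow the notation of \cite[Chaps. I, VI]{Mac}. Throughout, $q,t\in(-1,1)$ are fixed, and
\[
\theta=\frac{1-q}{1-t},\qquad c_r=(-1)^{r-1}\theta^{-r}\,\frac{1-q^r}{1-t^r},\qquad \varrho=\max\{|q|,|t|,\tfrac12\}.
\]
The letter $C$ denotes constants $\geq1$ that depend only on $q,t$ and may change from line to line. Constants $C_r$ may also depend on $r$.

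\subsection{Partitions and Macdonald functions}
The box $(i,j)$ lies in row $i$ and column $j$, and its content is $j-i$. We write $\la^{[k]}=(\la_{k+1},\la_{k+2},\dots)$, and $f^\la$ is the number of standard tableaux of shape $\la$. Put
\[
b(a,l)=\frac{1-q^at^{l+1}}{1-q^{a+1}t^{l}}\quad(a,l\geq0),\qquad v(a,l)=\frac{b(a,l)}{b(a,l-1)}\quad(a\geq0,\ l\geq1).
\]
These numbers are positive, and
\begin{equation}\label{e:decay}
|\log b(a,l)|\leq C\varrho^{a+l},\qquad |\log v(a,l)|\leq C\varrho^{a+l}.
\end{equation}
Let $b_\la(s)=b(a,l)$ if $s\in\la$ has arm $a$ and leg $l$, let $b_\la(s)=1$ if $s\notin\la$, and let $b_\la=\prod_sb_\la(s)$.

Let $\Lambda$ be the algebra of real symmetric functions with Macdonald's scalar product. The bases $P_\la$ and $Q_\la=b_\la P_\la$ are dual, and $g_r=Q_{(r)}$. If $\Delta$ is the coproduct with $\Delta p_r=p_r\otimes1+1\otimes p_r$, then
\begin{equation}\label{e:hopf}
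\langle f,FG\rangle=\langle\Delta f,F\otimes G\rangle,\qquad
\langle p_\mu,g_{|\mu|}\rangle=1,\qquad
\langle p_\mu,e_{|\mu|}\rangle=\theta^{|\mu|}\prod_{r\in\mu}c_r .
\end{equation}

Let $\mathcal R$ and $\mathcal C$ be the unions of the rows and of the columns that meet $\la/\mu$. The Pieri rules \cite[VI, (6.24)]{Mac} are
\begin{align*}
g_rP_\mu&=\sum_\la\varphi_{\la/\mu}P_\la,&\varphi_{\la/\mu}&=\prod_{s\in\mathcal C}b_\la(s)/b_\mu(s),\\
g_rQ_\mu&=\sum_\la\psi_{\la/\mu}Q_\la,&\psi_{\la/\mu}&=\prod_{s\in\mathcal R\setminus\mathcal C}b_\mu(s)/b_\la(s),\\
e_rQ_\mu&=\sum_\la\varphi'_{\la/\mu}Q_\la,&\varphi'_{\la/\mu}&=\prod_{s\in\mathcal R}b_\mu(s)/b_\la(s),\\
e_rP_\mu&=\sum_\la\psi'_{\la/\mu}P_\la,&\psi'_{\la/\mu}&=\prod_{s\in\mathcal C\setminus\mathcal R}b_\la(s)/b_\mu(s).
\end{align*}
The first two sums run over horizontal $r$-strips $\la/\mu$, and the last two over vertical $r$-strips. All the coefficients are positive. Telescoping along each column gives
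\begin{equation}\label{e:psi}
\psi'_{\la/\mu}=\prod_{(i,j)\in\la/\mu}\ \prod_{h<i,\ \la_h=\mu_h}v(\mu_h-j,\,i-h).
\end{equation}
In particular $|\log\psi'_{\la/\mu}|\leq C|\la/\mu|$.

\begin{lem}\label{t:sqrt}
If $|\la|\leq n$, then $b_\la$ and the Pieri coefficients of every strip $\la/\mu$ lie between $e^{-C\sqrt n}$ and $e^{C\sqrt n}$.
\end{lem}
\begin{proof}
The diagram $\la$ has at most $\sqrt{2n}$ corners. From a box with arm $a$ and leg $l$ one reaches a corner by $a$ steps to the right and at most $l$ steps down. So at most $(h+1)^2\sqrt{2n}$ boxes have $a+l=h$. By \eqref{e:decay}, $\sum_s|\log b_\la(s)|\leq C\sqrt n$, and the same holds for $\mu$.
\end{proof}

\subsection{$\la$-ring notation and the Murnaghan--Nakayama rule}
An alphabet $A$ is specified by its power sums $p_r(A)$, which are additive in $A$. The multiparametric Murnaghan--Nakayama rule \cite[Corollary 3.2]{JL} states that
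\begin{equation}\label{e:MN}
\exp\Big(\sum_{r\geq1}\frac1r\,\frac{1-t^r}{1-q^r}\,p_r(A)\,p_r\Big)P_\mu=\sum_{\la\supset\mu}Q_{\la/\mu}(A)\,P_\la .
\end{equation}
We choose $A=(q+qt+qt^2+\cdots)-(1+t+t^2+\cdots)$. The exponential is then $\exp(-\sum_rp_r/r)=\sum_r(-1)^re_r$. So the unitriangular matrix $\mathsf M=(Q_{\la/\mu}(A))$ has entries $(-1)^{|\la/\mu|}\psi'_{\la/\mu}$ on vertical strips and $0$ elsewhere. Taking logarithms in \eqref{e:MN}, we get
\begin{equation}\label{e:log}
\langle p_rP_\mu,Q_\la\rangle=-r\,(\log\mathsf M)_{\la\mu},\qquad r=|\la|-|\mu|\geq1.
\end{equation}
This vanishes unless $\mu\subset\la$.

\subsection{The Young graph and the Thoma simplex}
When $\la/\mu$ is one box, we give the edge from $\mu$ to $\la$ the weight $\psi'_{\la/\mu}\in[C^{-1},C]$. The weight of a path is the product of the weights of its edges. For $\mu\subset\la$, the total weight of the paths from $\mu$ to $\la$ is
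\[
\dim(\mu,\la)=\langle p_1^{|\la/\mu|}P_\mu,Q_\la\rangle\geq C^{-|\la/\mu|}.
\]
We put $\dim\la=\dim(\emptyset,\la)$. More generally $\dim F=\langle p_1^n,F\rangle$ for $F\in\Lambda$ of degree $n$. By \eqref{e:hopf}, $\dim F/(\deg F)!$ is multiplicative in $F$, and $\dim g_r=1$, $\dim e_r=\theta^r$.

For $\la\vdash n$, let $\PP_\la$ be the probability measure on paths $\emptyset=\la^{(0)}\subset\dots\subset\la^{(n)}=\la$ that is proportional to the weight. For homogeneous $f$ of degree at most $n$, put
\[
\Phi_\la(f)=\langle p_1^{n-\deg f}f,Q_\la\rangle/\dim\la .
\]
The \emph{Martin kernel} is $\Phi_\la(P_\mu)=\dim(\mu,\la)/\dim\la$. The $(q,t)$-Green polynomials \cite[VI.8]{Mac} satisfy $\langle p_\mu,J_\la\rangle=X^\la_\mu(q,t)\prod_{r\in\mu}(1-q^r)$, where the integral form $J_\la$ is a nonzero multiple of $Q_\la$. Hence
\begin{equation}\label{e:green}
\frac{X^{\la}_{\mu\cup(1^{n-|\mu|})}(q,t)}{X^{\la}_{(1^n)}(q,t)}=\Phi_\la(p_\mu)\prod_{r\in\mu}\frac{(1-q)^r}{1-q^r}.
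\end{equation}

The \emph{Thoma simplex} $\Omega$ is the set of pairs $\omega=(\alpha,\beta)$ of weakly decreasing non-negative sequences with $\gamma:=1-\sum\alpha_i-\sum\beta_j\geq0$. It is compact for coordinatewise convergence. To $\la\vdash n$ we attach the point $\omega(\la)$ with coordinates $(\la_i-i+\frac12)_+/n$ and $(\la'_j-j+\frac12)_+/n$. As $n\to\infty$, the relation $\omega(\la)\to\omega$ means that $\la_i/n\to\alpha_i$ and $\la'_j/n\to\beta_j$ for all $i,j$. Every $\omega$ is such a limit: take a square of side $\lceil\sqrt{\gamma N}+N^{1/4}\rceil$, extend its rows by $\lfloor\alpha_iN\rfloor$ and its columns by $\lfloor\beta_jN\rfloor$, and let $N\to\infty$.

We regard $\omega$ as the alphabet with
\begin{equation}\label{e:spec}
p_1(\omega)=1,\qquad p_r(\omega)=\sum_i\alpha_i^r+c_r\sum_j\beta_j^r\quad(r\geq2).
\end{equation}
The parameters called $\beta_j$ in \cite{Mat,BP} are our $\beta_j/\theta$.

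\begin{lem}\label{t:separate}
The functions $p_r$ are continuous on $\Omega$ and separate its points.
\end{lem}
\begin{proof}
Continuity follows from $\alpha_i,\beta_i\leq1/i$. Let $\omega\neq\tilde\omega$. Let $x>0$ be the largest number whose multiplicity among the $\alpha_i$, or among the $\beta_j/\theta$, differs for the two points. Let $m,m'$ be the two differences of multiplicities. As $r\to\infty$,
\[
x^{-r}\big(p_r(\omega)-p_r(\tilde\omega)\big)=m+(-1)^{r-1}m'+o(1),
\]
which does not tend to $0$.
\end{proof}

The automorphism $p_r\mapsto\theta^rc_rp_r$ sends $P_\la(q,t)$ to $Q_{\la'}(t,q)=b_\la^{-1}P_{\la'}(t,q)$ \cite[VI, (5.1)]{Mac}. Exchanging $q$ and $t$ inverts $\theta$ and $c_r$. For $\la\vdash n$ and $\omega'=(\beta,\alpha)$ it follows that
\begin{equation}\label{e:dual}
\dim_{q,t}\la=\theta^nb_\la\dim_{t,q}\la',\qquad
P_\la(\omega;q,t)=\theta^{-n}b_\la^{-1}P_{\la'}(\omega';t,q).
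\end{equation}

\section{Locality of the Murnaghan--Nakayama coefficients}
\subsection{Exponential decay}
For a skew diagram $\la/\mu$ with $r\geq1$ boxes, define
\[
\chi(\la/\mu)=\langle p_rP_\mu,Q_\la\rangle/\dim(\mu,\la).
\]
List the contents of its boxes in weakly increasing order. The largest difference between two consecutive terms is called the \emph{gap} of $\la/\mu$; it is $0$ if $r=1$. For Schur functions, $\chi$ vanishes when the gap exceeds $1$. In general we have the following substitute.

\begin{lem}\label{t:local}
If $\la/\mu$ has $r$ boxes and gap $d$, then $|\chi(\la/\mu)|\leq C_r\varrho^{d}$.
\end{lem}
\begin{proof}
Since $\dim(\mu,\la)\geq C^{-r}$, it suffices to bound \eqref{e:log}. We may restrict $\mathsf M$ to the partitions between $\mu$ and $\la$. There are at most $2^r$ of them, the entries are bounded by $C^r$, and
\begin{equation}\label{e:logpoly}
\log\mathsf M=\sum_{k=1}^r(-1)^{k-1}(\mathsf M-1)^k/k .
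\end{equation}
This proves the lemma for $d\leq1$.

Let $d\geq2$. Cut $\la/\mu$ at the gap into a part $S_1$ with the larger contents and a part $S_2$ with the smaller ones. If one box of a skew diagram lies weakly above and weakly to the left of another, then the rectangle that they span lies in the diagram, and all contents between theirs occur. Hence every box of $S_1$ is strictly above and strictly to the right of every box of $S_2$. The partitions between $\mu$ and $\la$ therefore correspond to pairs of order ideals of $S_1$ and $S_2$, and vertical strips correspond to pairs of vertical strips.

Apply \eqref{e:psi} to a vertical strip $\nu/\kappa$ inside $\la/\mu$. The factors with $(i,j)\in S_1$ depend only on the ideals of $S_1$. The factors with $(i,j)\in S_2$ depend only on the ideals of $S_2$, except when row $h$ meets $S_1$. There are at most $r^2$ exceptional factors $v(\kappa_h-j,i-h)$. For each of them $(h,\mu_h+1)\in S_1$, so
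\[
(\kappa_h-j)+(i-h)\geq(\mu_h+1-h)-(j-i)-1\geq d-1 .
\]
Omit these factors. By \eqref{e:decay}, the entries of $\mathsf M$ change by at most $C_r\varrho^d$, and we obtain a tensor product $\mathsf M_1\otimes\mathsf M_2$ of unitriangular matrices. Its logarithm is $\log\mathsf M_1\otimes1+1\otimes\log\mathsf M_2$. The $(\la,\mu)$ entry of this matrix is $0$, because $S_1$ and $S_2$ are both nonempty. The lemma now follows from \eqref{e:logpoly}.
\end{proof}

\begin{lem}\label{t:blocks}
Let $\la\vdash n$, and let $(m_i,m_i+r_i]$, $1\leq i\leq k$, be disjoint subintervals of $(0,n]$ with integer endpoints. Then
\[
\EE_\la\prod_{i=1}^k\chi\big(\la^{(m_i+r_i)}/\la^{(m_i)}\big)=\Phi_\la(p_{r_1}\cdots p_{r_k}).
\]
\end{lem}
\begin{proof}
Multiply $P_\emptyset$ successively by power sums, using $p_{r_i}$ for the $i$-th interval and $p_1$ for each step outside the intervals. Expand in the basis $P_\kappa$ after every multiplication. The coefficient of $P_\la$ is the left side times $\dim\la$. It is also the right side times $\dim\la$, because $\Lambda$ is commutative.
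\end{proof}

\subsection{Diagrams with short rows and columns}
In a diagram with short rows and columns, consecutive boxes of a random path are rarely close to each other. The exceptional probability is small enough to absorb any factor $C^n$.

\begin{prop}\label{t:short}
For every $r\geq2$ and $\delta>0$ there is $\eta>0$ with the following property. If $|\tau|\leq n$ and $\tau_1,\tau'_1\leq\eta n$, then
\[
\PP_\tau\Big(\sum_{m=0}^{|\tau|-r}\big|\chi(\tau^{(m+r)}/\tau^{(m)})\big|>\delta n\Big)\leq4^{-n}.
\]
\end{prop}
\begin{proof}
Let $C_r$ be as in Lemma \ref{t:local}, and choose an integer $d\geq1$ with $C_r\varrho^d\leq\delta/2$. Call a step of a path \emph{close} if the content of its box differs by at most $rd$ from that of the preceding box. If step $m+2$ is not close, then $\tau^{(m+r)}/\tau^{(m)}$ has gap greater than $d$, so $|\chi|\leq\delta/2$ for this diagram. The event in question thus forces at least $\delta'n$ close steps, where $\delta'=\delta/(2C_r)$.

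Give the box $(i,j)\in\tau$ the mass $(\tau_i+\tau'_j)/(2n)\leq\eta$, and give a path the product of the masses of its boxes. The boxes that can be added to a diagram lie in distinct rows and in distinct columns, so those in $\tau$ have total mass at most $1$. They also have distinct contents, so those that make a close step have total mass at most $\eta'=(2rd+1)\eta$. We assume $\eta'\leq1$. The paths for which a prescribed set of $k$ steps is close then have total mass at most $\eta'^{\,k}$. Hence the paths with at least $\delta'n$ close steps have total mass at most $2^n\eta'^{\,\delta'n}$.

All paths to $\tau$ have the same mass. Since $\tau_i+\tau'_j$ exceeds the hook length of $(i,j)$, the hook formula shows that this mass is at least
\[
\frac{|\tau|!}{(2n)^{|\tau|}f^\tau}\geq\frac{e^{-2n}}{f^\tau}.
\]
So the proportion of paths with at least $\delta'n$ close steps is at most $(2e^2\eta'^{\,\delta'})^n$. Every path has weight between $C^{-n}$ and $C^n$, so the $\PP_\tau$-probability is at most $(2e^2C^2\eta'^{\,\delta'})^n$. This is at most $4^{-n}$ for small $\eta$.
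\end{proof}

\section{Removing the long rows and columns}
Fix $k,l\geq1$. For $\la\vdash n$, let $\sigma=\la^{[k]}$, and let $\tau$ be $\sigma$ with its first $l$ columns removed. We compare $Q_\la$ with the product
\begin{equation}\label{e:G}
G=g_{\la_1}\cdots g_{\la_k}\,e_{\sigma'_1}\cdots e_{\sigma'_l}\,Q_\tau .
\end{equation}
In this section the terms $o(n)$ may depend on $k$ and $l$.

\subsection{An upper bound}
\begin{prop}\label{t:upper}
In the expansion $G=\sum_\kappa G_\kappa Q_\kappa$, all $G_\kappa$ are non-negative, and $G_\la\geq e^{-C(k+l)\sqrt n}$.
\end{prop}
\begin{proof}
Non-negativity follows from the Pieri rules. Inserting a new first column in a diagram adds a vertical strip, and inserting a new first row adds a horizontal strip. So $G_\la$ is at least a product of $k+l$ Pieri coefficients, and Lemma \ref{t:sqrt} applies.
\end{proof}

\subsection{A lower bound for the dimension}
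\begin{lem}\label{t:glue}
Suppose that $\kappa$ consists of a rectangle with $a$ rows and $x$ columns, a partition $\pi$ to its right with $l(\pi)\leq a$, and a partition $\nu$ below it with $\nu_1\leq x$. Then
\[
\dim\kappa\geq C^{-ax-1}\binom{|\pi|+|\nu|}{|\pi|}\dim\pi\,\dim\nu .
\]
\end{lem}
\begin{proof}
Fill the rectangle first, in a fixed order; this has weight at least $C^{-ax}$. Then follow any shuffle of a path to $\pi$ and a path to $\nu$. By \eqref{e:psi}, a box of $\pi$ has the same weight as in the path to $\pi$. A box $(i,j)$ below the rectangle has its weight in the path to $\nu$, multiplied by one factor for each row $h\leq a$. These rows have length at least $x$, so the logarithm of the extra factors is at most $C\varrho^{(x-j)+(i-a)}$ in absolute value. The sum of these bounds over all $i>a$ and $j\leq x$ is bounded by a constant.
\end{proof}

\begin{lem}\label{t:few}
Uniformly over partitions $\pi$ with $|\pi|\leq n$,
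\begin{align*}
\dim\pi&\geq e^{-o(n)}\,|\pi|!\big/\textstyle\prod_i\pi_i!&&\text{if } l(\pi)\leq k,\\
\dim\pi&\geq e^{-o(n)}\,\theta^{|\pi|}\,|\pi|!\big/\textstyle\prod_j\pi'_j!&&\text{if }\pi_1\leq l.
\end{align*}
\end{lem}
\begin{proof}
Let $l(\pi)\leq k$ and $L=\lceil\sqrt n\rceil$, and suppose that exactly $a$ parts of $\pi$ are at least $kL$. For $i\leq a$ put $\nu_i=\pi_i-kL$ and $\zeta_i=(a+1-i)L$. Then $\zeta+\nu\subset\pi$ and $|\pi|-|\nu|\leq k^2L$.

Consider the paths that first reach $\zeta$ in a fixed way, then lengthen the rows according to a standard tableau of shape $\nu$, and finally reach $\pi$ in a fixed way. In the middle stage the lengths of consecutive rows among the first $a$ differ by at least $L$. By \eqref{e:decay} and \eqref{e:psi}, each step of this stage has weight at least $\exp(-C\varrho^L)$. Hence $\dim\pi\geq C^{-k^2L}\exp(-Cn\varrho^L)f^\nu$. The Frobenius formula for $f^\nu$ gives
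\[
f^\nu\geq(n+k)^{-k^2}\frac{|\nu|!}{\prod_i\nu_i!}\geq(n+k)^{-k^2}n^{-k^2L}\frac{|\pi|!}{\prod_i\pi_i!}.
\]
This proves the first inequality. The second follows by \eqref{e:dual} and Lemma \ref{t:sqrt}.
\end{proof}

\begin{prop}\label{t:lower}
Let $\omega=(\alpha,\beta)\in\Omega$. There are numbers $\varepsilon_{k,l}\geq0$, tending to $0$ along some sequence with $k,l\to\infty$, such that
\[
\dim G\leq e^{\varepsilon_{k,l}n+o(n)}\dim\la
\]
whenever $n\to\infty$ and $\omega(\la)\to\omega$.
\end{prop}
\begin{proof}
Put $x=\la_{k+1}$ and $y=\sigma'_{l+1}$. Apply Lemma \ref{t:glue} to $\la$ with the $k\times x$ rectangle. To its right lies the partition with rows $\la_i-x$ ($i\leq k$), and below it lies $\sigma$. Apply the lemma again to $\sigma$ with the $y\times l$ rectangle. To its right lies $\tau$, and below it lies the partition with columns $\sigma'_j-y$ ($j\leq l$). With Lemma \ref{t:few} we obtain
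\[
\dim\la\geq e^{-o(n)}C^{-kx-ly}\,\frac{(n-kx)!\,(|\sigma|-ly)!}{|\sigma|!}\cdot
\frac{\theta^{\sigma'_1+\dots+\sigma'_l}\dim\tau}{|\tau|!\prod_{i\leq k}(\la_i-x)!\prod_{j\leq l}(\sigma'_j-y)!}.
\]
On the other hand,
\[
\dim G=\frac{n!\;\theta^{\sigma'_1+\dots+\sigma'_l}\dim\tau}{|\tau|!\prod_{i\leq k}\la_i!\prod_{j\leq l}\sigma'_j!}.
\]
Therefore
\[
\frac{\dim G}{\dim\la}\leq e^{o(n)}\frac{(Cn)^{kx+ly}}{(x!)^k(y!)^l}.
\]
Now $x!\geq(x/e)^x$, $x/n\to\alpha_{k+1}$ and $y/n\to\beta_{l+1}$. So we may take
\[
\varepsilon_{k,l}=k\,\mathsf h(\alpha_{k+1})+l\,\mathsf h(\beta_{l+1}),\qquad \mathsf h(z)=z\log(eC/z),
\]
where $\mathsf h(0)=0$. The function $\mathsf h$ is continuous and increasing on $[0,1]$.

Suppose that $k\,\mathsf h(\alpha_{k+1})\geq c>0$ for all large $k$. Then $\alpha_{k+1}\geq k^{-2}$ for large $k$, and hence $\alpha_{k+1}\geq c/(3k\log k)$ for large $k$. This contradicts $\sum\alpha_i\leq1$. So $\liminf_k k\,\mathsf h(\alpha_{k+1})=0$, and the same holds for $\beta$.
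\end{proof}

\section{An asymptotic formula for the $(q,t)$-Green polynomials}
\subsection{The asymptotic formula}
Fix $r\geq2$. Cut a path to a partition of $n$ into $J=\lfloor n/r\rfloor$ blocks of $r$ steps and a remainder, and put
\[
\chi_m=\chi\big(\la^{(mr)}/\la^{(mr-r)}\big),\qquad \bar\chi_r=\frac1J\sum_{m=1}^J\chi_m .
\]

\begin{prop}\label{t:conc}
If $n\to\infty$ and $\omega(\la)\to\omega$, then $\PP_\la(|\bar\chi_r-p_r(\omega)|>\epsilon)\to0$ for every $\epsilon>0$.
\end{prop}
\begin{proof}
By Lemma \ref{t:local} there is $B\geq\max\{1,|c_r|\}$ that bounds $|\chi|$ on all skew diagrams with $r$ boxes. Let $u$ be real with $|u|\leq1/(2B)$. We first prove
\begin{equation}\label{e:moment}
\limsup_{n\to\infty}\frac1J\log\EE_\la\prod_{m=1}^J(1+u\chi_m)\leq u\,p_r(\omega).
\end{equation}
Let $\delta>0$, and take $\eta$ from Proposition \ref{t:short}. Fix $k,l$ with $\alpha_{k+1},\beta_{l+1}<\eta$, and define $\sigma,\tau,G$ as in \eqref{e:G}. Then $\tau_1,\tau'_1\leq\eta n$ for large $n$.

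Put $F=(p_1^r+up_r)^Jp_1^{\,n-rJ}$. By Lemma \ref{t:blocks}, for every $\kappa\vdash n$,
\[
\langle F,Q_\kappa\rangle=\dim\kappa\cdot\EE_\kappa\prod_m(1+u\chi_m)\geq0 .
\]
Hence $\langle F,G\rangle\geq G_\la\langle F,Q_\la\rangle$, and Propositions \ref{t:upper} and \ref{t:lower} give
\begin{equation}\label{e:compare}
\EE_\la\prod_m(1+u\chi_m)\leq e^{\varepsilon_{k,l}n+o(n)}\,\frac{\langle F,G\rangle}{\dim G}.
\end{equation}

We compute the last ratio with \eqref{e:hopf}. Label the factors $g_{\la_i}$, $e_{\sigma'_j}$ and $Q_\tau$ of $G$ by the letters $i$, $-j$ and $0$. Under the iterated coproduct, $p_1^r$ becomes a sum over all words of length $r$ in these letters, while $p_r$ becomes a sum over the constant words. Accordingly, choose a uniformly random word of length $n$ with $\la_i$ letters $i$, $\sigma'_j$ letters $-j$ and $|\tau|$ letters $0$. Independently, choose a path with law $\PP_\tau$, and match its steps in order with the letters $0$. Cut the word into $J$ blocks of length $r$ and a remainder. Define $Y_m$ and $Z_m$ as follows.
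\begin{itemize}
\item If block $m$ repeats one positive letter, then $Y_m=1$. If it repeats one negative letter, then $Y_m=c_r$. Otherwise $Y_m=0$.
\item If block $m$ consists of zeros, then $Z_m$ is the value of $\chi$ on the $r$ matching steps of the path. Otherwise $Z_m=0$.
\end{itemize}
We have $Y_mZ_m=0$. By \eqref{e:hopf} and Lemma \ref{t:blocks} for $\tau$,
\[
\frac{\langle F,G\rangle}{\dim G}=\EE\prod_m(1+uY_m+uZ_m)=\EE\prod_m(1+uY_m)(1+uZ_m).
\]

By Proposition \ref{t:short}, $\sum_m|Z_m|\leq\delta n$ outside an event of probability at most $4^{-n}$. That event contributes at most $2^{-n}$ to the expectation. Outside it, $\prod_m(1+uZ_m)\leq e^{\delta n}$.

Our random word is a word with independent letters, of probabilities $\la_i/n$, $\sigma'_j/n$ and $|\tau|/n$, conditioned on its letter counts. These counts are the most likely among at most $(n+1)^{k+l+1}$ possibilities. For independent letters the $Y_m$ are independent, with mean
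\[
y_n=\sum_{i\leq k}(\la_i/n)^r+c_r\sum_{j\leq l}(\sigma'_j/n)^r\in[-B,B].
\]
It follows that
\[
\frac{\langle F,G\rangle}{\dim G}\leq e^{\delta n}(n+1)^{k+l+1}(1+uy_n)^J+2^{-n}.
\]
The last term is smaller than the first, since $1+uy_n\geq\frac12$. By \eqref{e:compare}, the left side of \eqref{e:moment} is thus at most
\[
r\varepsilon_{k,l}+r\delta+u\Big(\sum_{i\leq k}\alpha_i^r+c_r\sum_{j\leq l}\beta_j^r\Big).
\]
Let $k,l\to\infty$ so that $\varepsilon_{k,l}\to0$, and then let $\delta\to0$. This proves \eqref{e:moment}.

Since $1+z\geq e^{z-z^2}$ for $|z|\leq\frac12$, we deduce that
\[
\EE_\la\exp\big(uJ(\bar\chi_r-p_r(\omega))\big)\leq\exp\big(JB^2u^2+o(n)\big).
\]
For $\epsilon\leq1$, Markov's inequality with $u=\pm\epsilon/(2B^2)$ bounds the probability in the statement by $2\exp(-J\epsilon^2/(4B^2)+o(n))$.
\end{proof}

We can now state the main result.

\begin{thm}\label{t:main}
Let $q,t\in(-1,1)$. For every homogeneous $f\in\Lambda$,
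\[
\lim_{n\to\infty}\ \max_{\la\vdash n}\big|\Phi_\la(f)-f(\omega(\la))\big|=0 .
\]
In particular, formula \eqref{e:main} holds.
\end{thm}
\begin{proof}
As $\Omega$ is compact and $f$ is continuous on it, it suffices to show that $\Phi_\la(f)\to f(\omega)$ when $n\to\infty$ and $\omega(\la)\to\omega$. Multiplying $f$ by $p_1$ changes neither side, so we may assume that $f=p_{r_1}\cdots p_{r_k}$ with all $r_i\geq2$.

Expand $\bar\chi_{r_1}\cdots\bar\chi_{r_k}$ as an average over $k$-tuples of blocks. All terms are uniformly bounded, and the blocks are disjoint for all but a fraction $O(1/n)$ of the tuples. By Lemma \ref{t:blocks},
\[
\Phi_\la(f)=\EE_\la\big[\bar\chi_{r_1}\cdots\bar\chi_{r_k}\big]+O(1/n).
\]
By Proposition \ref{t:conc}, this tends to $p_{r_1}(\omega)\cdots p_{r_k}(\omega)$. Formula \eqref{e:main} follows from \eqref{e:green} and \eqref{e:spec}.
\end{proof}

\subsection{The Martin boundary and the law of large numbers}
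\begin{thm}\label{t:martin}
Let $\la$ run through a sequence of partitions with $n=|\la|\to\infty$. The ratios $\dim(\mu,\la)/\dim\la$ converge for all $\mu$ if and only if all the limits
\[
\alpha_i=\lim\la_i/n,\qquad\beta_j=\lim\la'_j/n
\]
exist. In that case they converge to $P_\mu(\omega)$, where $\omega=(\alpha,\beta)$. Thus the Martin boundary is homeomorphic to $\Omega$.
\end{thm}
\begin{proof}
If $\omega(\la)\to\omega$, apply Theorem \ref{t:main} to $f=P_\mu$. Conversely, if the ratios converge, then every $P_\mu$ takes the same value at all limit points of $\omega(\la)$. By Lemma \ref{t:separate} there is only one limit point. Finally, every $\omega$ occurs as a limit, and $\omega\mapsto(P_\mu(\omega))_\mu$ is a continuous injection of a compact space.
\end{proof}

A non-negative function $H$ on partitions is called \emph{harmonic} if $H(\emptyset)=1$ and $H(\mu)=\sum_\la\psi'_{\la/\mu}H(\la)$, where $\la/\mu$ runs over single boxes. It defines a random infinite path $(\la^{(n)})_{n\geq0}$: an initial segment ending at $\la$ has probability equal to its weight times $H(\la)$. By Theorem \ref{t:martin} we have $P_\la(\omega)\geq0$, so $H_\omega(\la)=P_\la(\omega)$ is harmonic. For $H_\omega$, the law of $\la^{(n)}$ is
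\[
M^\omega_n(\la)=\dim\la\cdot P_\la(\omega).
\]

\begin{thm}\label{t:lln}
(i) For every harmonic $H$, the points $\omega(\la^{(n)})$ converge almost surely. The law $\mathfrak m$ of the limit is the unique probability measure on $\Omega$ with $H=\int H_\omega\,d\mathfrak m(\omega)$.

(ii) For every $\omega=(\alpha,\beta)\in\Omega$ and $H=H_\omega$, almost surely
\[
\la^{(n)}_i/n\to\alpha_i,\qquad(\la^{(n)})'_j/n\to\beta_j\qquad\text{for all }i,j.
\]
\end{thm}
\begin{proof}
We use the ergodic method of \cite{VK}. For $n\geq|\mu|$, the conditional probability that the path visits $\mu$, given $\la^{(n)},\la^{(n+1)},\dots$, is $\dim\mu\cdot\Phi_{\la^{(n)}}(P_\mu)$. This is a bounded reverse martingale with mean $\dim\mu\cdot H(\mu)$, so it converges almost surely. By Theorem \ref{t:martin}, $\omega(\la^{(n)})$ converges almost surely, and taking expectations gives $H(\mu)=\int P_\mu\,d\mathfrak m$. Uniqueness follows from Lemma \ref{t:separate} and the Stone--Weierstrass theorem. For $H=H_\omega$, uniqueness forces $\mathfrak m$ to be the point mass at $\omega$, which is (ii).
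\end{proof}

\begin{rem}
By (i), the extreme harmonic functions are exactly the $H_\omega$. This is Matveev's theorem \cite{Mat}, so we obtain a different proof of it. It also shows that the Martin boundary and the minimal boundary coincide.
\end{rem}

\section{A central limit theorem}
In this section we remove one letter from the alphabet $\omega$ and show that this removes the first row of a random diagram, up to a bounded error. The coupling is a two-level Macdonald process in the sense of \cite{BC}. For Schur functions, a comparison with letter counts was used by Bufetov \cite{Buf}.

\subsection{Removing the first row}
A skew diagram $\la/\nu$ is a horizontal strip exactly when $\nu/\la^{[1]}$ is a horizontal strip and $\nu_1\leq\la_1$.

\begin{lem}\label{t:complement}
For every horizontal strip $\la/\nu$, we have $C^{-1}\leq\psi_{\la/\nu}/\varphi_{\nu/\la^{[1]}}\leq C$.
\end{lem}
\begin{proof}
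Let $I$ be the set of $j\leq\la_1$ with $\la'_j=\nu'_j$. These are the columns of $\la$ that miss $\la/\nu$, and also the columns that meet $\nu/\la^{[1]}$. We have $b_\nu(s)=b_\la(s)$ when neither the row nor the column of $s$ meets $\la/\nu$. Hence
\[
\psi_{\la/\nu}=\prod_{j\in I}\prod_i\frac{b_\nu(i,j)}{b_\la(i,j)},\qquad
\varphi_{\nu/\la^{[1]}}=\prod_{j\in I}\prod_i\frac{b_\nu(i,j)}{b_{\la^{[1]}}(i,j)}.
\]
Since $b_\la(i+1,j)=b_{\la^{[1]}}(i,j)$, the quotient is $\prod_{j\in I}b_\la(1,j)^{-1}$. The box $(1,j)$ has arm $\la_1-j$, so \eqref{e:decay} bounds the logarithm of this product.
\end{proof}

If $\alpha_1<1$, let $\omega^*\in\Omega$ be obtained from $\omega$ by deleting $\alpha_1$ and dividing the other coordinates by $1-\alpha_1$. If $\alpha_1=1$, choose $\omega^*$ arbitrarily.

\begin{prop}\label{t:couple}
Suppose that $\alpha_1>\alpha_2$. There are $K,c>0$ such that for every $n$ there is a random horizontal strip $\la/\nu$ with the following properties.
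\begin{enumerate}
\item[(a)] The law of $\la$ is $M^\omega_n$.
\item[(b)] The size $\xi=|\la/\nu|$ is binomial with parameters $n$ and $\alpha_1$. Given $\xi$, the law of $\nu$ is $M^{\omega^*}_{n-\xi}$.
\item[(c)] The number $D=|\nu/\la^{[1]}|=\la_1-\xi$ satisfies $\PP(D=d)\leq Ke^{-cd}$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the difference alphabet $A=\omega-\alpha_1$. For homogeneous $f$ we have $f(A)=(1-\alpha_1)^{\deg f}f(\omega^*)$, so $P_\nu(A)\geq0$. Give the strip $\la/\nu$, with $\la\vdash n$, the probability
\[
\dim\la\cdot\psi_{\la/\nu}\,\alpha_1^{|\la/\nu|}\,P_\nu(A).
\]
The sum over $\nu$ is $M_n^\omega(\la)$ by the branching rule \cite[VI, (7.9$'$), (7.14$'$)]{Mac}. This gives (a). For $|\nu|=n-m$ we have
\[
\sum_\la\psi_{\la/\nu}\dim\la=\dim(g_mQ_\nu)=\binom nm\dim\nu,
\]
which gives (b).

Fix $\la$ of positive probability. By the Pieri rule,
\begin{equation}\label{e:pieriA}
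\sum_{|\nu/\la^{[1]}|=d}\varphi_{\nu/\la^{[1]}}P_\nu(A)=g_d(A)\,P_{\la^{[1]}}(A),
\end{equation}
and all terms are non-negative. In particular $P_{\la^{[1]}}(A)>0$. Compare the probability of $\la/\nu$ with that of $\la/\la^{[1]}$. By Lemma \ref{t:complement} and \eqref{e:pieriA},
\[
\PP(D=d\mid\la)\leq\alpha_1^{-d}\sum_{|\nu/\la^{[1]}|=d}\frac{\psi_{\la/\nu}P_\nu(A)}{\psi_{\la/\la^{[1]}}P_{\la^{[1]}}(A)}\leq C^2\alpha_1^{-d}g_d(A).
\]
Finally, \eqref{e:spec} gives
\[
\sum_dg_d(A)z^d=e^{\gamma z/\theta}\prod_{i\geq2}\frac{(t\alpha_iz;q)_\infty}{(\alpha_iz;q)_\infty}\prod_{j\geq1}(1+\beta_jz/\theta).
\]
This function is holomorphic for $|z|<1/\alpha_2$, and that disc contains $1/\alpha_1$. So $\alpha_1^{-d}g_d(A)$ decays exponentially.
\end{proof}

\subsection{Gaussian fluctuations}
\begin{thm}\label{t:clt}
Let $q,t\in(-1,1)$, $\omega\in\Omega$ and $k,l\geq0$. Suppose that
\[
\alpha_1>\dots>\alpha_k>\alpha_{k+1},\qquad\beta_1>\dots>\beta_l>\beta_{l+1},
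\]
and put $x=(\alpha_1,\dots,\alpha_k,\beta_1,\dots,\beta_l)$. In $n$ independent trials, let $\xi_a$ count the occurrences of outcome $a$, where the outcomes $1,\dots,k+l$ are mutually exclusive and have probabilities $x_a$. There are $K,c>0$, independent of $n$, and a coupling of $\xi$ with a partition $\la$ of law $M_n^\omega$, such that for all $d\geq0$,
\[
\PP\Big(\sum_{i\leq k}|\la_i-\xi_i|+\sum_{j\leq l}|\la'_j-\xi_{k+j}|\geq d\Big)\leq Ke^{-cd}.
\]
Consequently, the vector
\[
n^{-1/2}\big((\la_1,\dots,\la_k,\la'_1,\dots,\la'_l)-nx\big)
\]
converges in law to the centered Gaussian vector with covariance $\delta_{ab}x_a-x_ax_b$.
\end{thm}
\begin{proof}
We argue by induction on $k+l$, for all $q,t$ at once. The case $k+l=0$ is empty. By \eqref{e:dual}, transposing $\la$ exchanges $q$ with $t$ and $\alpha$ with $\beta$, so we may assume that $k\geq1$.

Take $\la/\nu$ from Proposition \ref{t:couple}, and put $\xi_1=|\la/\nu|$. Given $\xi_1$, apply the induction hypothesis to $\nu$, with the parameters $\omega^*$, $k-1$, $l$ and $n-\xi_1$. This produces $\xi_2,\dots,\xi_{k+l}$, and by (b) the vector $\xi$ has the required multinomial law. (If $\alpha_1=1$, then $k=1$, $l=0$, and this step is empty.) Moreover,
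\[
\la_1-\xi_1=D,\qquad\sum_{i\geq2}|\la_i-\nu_{i-1}|=D,\qquad|\la'_j-\nu'_j|\leq1 .
\]
So the error for $\la$ exceeds the error for $\nu$ by at most $2D+l$, and it has an exponential tail by (c). The last assertion follows from the central limit theorem for the multinomial law.
\end{proof}

\begin{rem}
Theorems \ref{t:main}, \ref{t:martin} and \ref{t:lln} place no condition on $\omega$. Theorem \ref{t:clt} assumes distinct frequencies, as does the conjecture of \cite{BP}. We do not treat the fluctuations of rows or columns with equal frequencies.
\end{rem}

\section{Special cases}
For $q=t$, Theorem \ref{t:main} is the theorem of Vershik and Kerov \cite{VK}. We record two other consequences.

\subsection{Hall--Littlewood functions and triangular matrices}
Let $q=0$, and let $1/t$ be the order of a finite field. Consider infinite upper unitriangular matrices over this field. A probability measure on them is \emph{central} if, for every $n$, the probability that the upper left $n\times n$ corner equals a given matrix depends only on the Jordan type of that matrix. Central measures are in affine bijection with harmonic functions, and under this bijection the Jordan types of the corners form the random path $(\la^{(n)})$; see \cite[Section 4]{GKV} and \cite{BP}. The ergodic measures thus correspond to the functions $H_\omega$. Theorems \ref{t:lln} and \ref{t:clt} give the following.

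\begin{cor}
For every ergodic central measure, including those with $\gamma>0$, the Jordan type of the $n\times n$ corner almost surely has row frequencies $\alpha_i$ and column frequencies $\beta_j$. If the positive $\alpha_i$ are distinct and the positive $\beta_j$ are distinct, then the corresponding rows and columns have jointly Gaussian fluctuations of order $\sqrt n$, with the covariance of Theorem \ref{t:clt}.
\end{cor}

The uniform measure has $\alpha_i=(1-t)t^{i-1}$ and $\beta=0$, and in this case we recover the limit theorems of Borodin \cite{Bor}.

\subsection{The $(q,t)$-Kostka polynomials}
Let $q,t\in[0,1)$, and let $\chi^\nu_\mu$ denote the irreducible characters of the symmetric group. We have $X^\la_\mu(q,t)=\sum_\nu\chi^\nu_\mu K_{\nu\la}(q,t)$ \cite[VI.8]{Mac}, and $K_{\nu\la}(q,t)\geq0$ by Haiman's theorem \cite{Hai}. So for $\la\vdash n$, the numbers
\[
f^\nu K_{\nu\la}(q,t)\big/X^\la_{(1^n)}(q,t),\qquad\nu\vdash n,
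\]
form a probability distribution.

\begin{cor}
Let $n\to\infty$ and $\omega(\la)\to(\alpha,\beta)$, and let $\nu$ have this distribution. Then $\omega(\nu)$ converges in probability to the point $\tilde\omega$ whose row frequencies are the numbers $(1-q)q^m\alpha_i$ and whose column frequencies are the numbers $(1-t)t^m\beta_j$. Here $m\geq0$ and $i,j\geq1$, and both families are arranged in decreasing order.
\end{cor}
\begin{proof}
In this proof, evaluate \eqref{e:spec} at $q=t=0$. The left side of \eqref{e:main} is the expectation of $\chi^\nu_{\mu\cup(1^{n-|\mu|})}/f^\nu$, and the right side is $p_\mu(\tilde\omega)$. By Theorem \ref{t:main} for $q=t=0$, this normalized character equals $p_\mu(\omega(\nu))+o(1)$, uniformly in $\nu$. Taking $\mu=(r)$ and $\mu=(r,r)$, we find that $p_r(\omega(\nu))\to p_r(\tilde\omega)$ in mean square. The result follows from Lemma \ref{t:separate} and the compactness of $\Omega$.
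\end{proof}

For $\la=(n)$ this is the law of large numbers of F\'eray and M\'eliot \cite{FM} for the $q$-Plancherel measure.

\end{document}
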